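# Self-diffusion in a Newtonian monolayer of colliding particles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study infinitely many hard hemispheres that slide on the lid of a vessel containing an ideal gas under gravity. They collide elastically with one another and with the atoms, and only the initial state is random. For every sufficiently small fixed concentration, and for all masses and gas densities, a tagged hemisphere converges under diffusive scaling to a nondegenerate Brownian motion. Its diffusion constant is given by the Green–Kubo formula, and the concentration of a colored subpopulation obeys the diffusion equation.

## Introduction.

A particle in a suspension diffuses while colliding with the solvent and with the other suspended particles. Rigorous theories of this motion usually replace the solvent by a prescribed noise. Deriving diffusion from Newton's equations, for infinitely many interacting particles and with all microscopic parameters fixed, is a long-standing problem [5, 25].

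We solve this problem for a monolayer. Hard molecules move on a plane at positive concentration, in contact with a three-dimensional ideal gas. An atom may hit several molecules, or the same molecule repeatedly, and all these recollisions are kept. Theorem 1 gives the invariance principle for a tagged molecule. Corollary 1 gives the macroscopic diffusion equation as a law of large numbers.

Earlier mechanical results concern other situations. Diffusion is known for equal masses on a line [14, 24] and for independent particles among periodic scatterers [6]. One or finitely many bodies in an ideal gas have been treated in limits where the mass ratio or the coupling degenerates [4, 9, 17]. The hard-sphere fluid has been treated in the Boltzmann–Grad limit [3]. At fixed parameters, Erdős and Tuyen proved the Bernoulli property for one confined molecule [11].

For infinitely many interacting particles, invariance principles are available when the dynamics is stochastic [1, 8, 15, 20]. We know of no earlier one for a deterministic system of mutually colliding particles at fixed positive concentration in more than one dimension.

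Our use of fast atoms has a precedent in Yarmola's proof of ergodicity for open particle-disk systems [27], which builds on [10]. There, very fast injected particles set the velocity of any disk in a short time. This control is then used to flush all particles out. Here, fast atoms grazing the tip of a molecule reset its velocity, and any other atom can be removed by undoing its kicks one at a time. The result is a Poincaré inequality whose constant grows more slowly than any power of the volume.

We combine this inequality with the resolvent method of Kipnis and Varadhan [15]. The use of velocity reversal in place of reversibility has precedents in [1, 2, 21]. Our tightness argument follows [26], and the construction of the dynamics follows Sinai's cluster method [23].

Section 1 describes the model and Section 2 states the results. Section 3 reduces Theorem 1 to three propositions, which are proved in Sections 4–7. Sections 8 and 9 prove the corollary and construct the dynamics.

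## 1. Model Description.

### 1.1 Molecules and atoms

The vessel is $\mathbb R^2\times(0,\infty)$, with points $(x,z)$, where $z$ is the depth below the lid. Molecule $i$ is the half ball of radius 1 centered at $(Q_i,0)$. It has mass 1 and slides without friction with velocity $V_i\in\mathbb R^2$. Molecules collide with each other as hard disks.

Atoms are points of mass $\kappa>0$ with velocity $v=(v_\parallel,v_z)$. They do not interact with each other, have acceleration $g>0$ in the $z$ direction, and reflect specularly from the lid.

A collision of an atom with a molecule is described by $\beta=(n,v)$. Here $n=(y,n_z)$ is the outer unit normal, $n_z>0$, and $w=V\cdot y-v\cdot n>0$. The outgoing velocities are

$$V'=V-jy,\qquad v'=v+\frac j\kappa\,n,\qquad j=\frac{2\kappa w}{1+\kappa|y|^2}.\tag{1.1}$$

We call $\{z\le1\}$ the *layer*. Every collision increases $v_z$, so $\ddot z\ge g$ along each atom. Hence an atom visits the layer at most once, for a time at most $t_0=\sqrt{8/g}$.

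### 1.2 The equilibrium dynamics

The temperature is 1. The equilibrium measure $\mathbb P$ is defined as follows.

- The centers form the hard-disk Gibbs process with activity $\zeta$. Its concentration is denoted by $\alpha$.
- The $V_i$ are independent with the standard Gaussian law $\gamma$.
- Given the centers, the atoms form a Poisson process outside the molecules, with intensity $\nu=\rho\,e^{\kappa gz-\kappa|v|^2/2}\,dx\,dz\,dv$.

For small $\zeta$ the Gibbs process is unique, invariant under Euclidean motions, and ergodic under translations. It is the local total variation limit of the Gibbs processes on large tori. Its correlation functions are bounded by powers of $\zeta$, and it is dominated by a Poisson process of intensity $\zeta$ [12, 22]. We also use the Mecke equation and the Poincaré inequality for Poisson processes [18].

Let $B_r$ be the disk of radius $r$ about $0$. Join two molecules if their centers are at distance at most 8, and call the components *clusters*. Solutions are required to have locally finitely many collisions, all binary and non-tangential.

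A solution is *tempered* if, on each bounded time interval, the speeds in the layer over $B_r$ are $O(\log r)$ and the clusters meeting $B_r$ have diameter $O(\log^2r)$. It is *$r$-tame* if, for $|t|\le\sqrt r$, these quantities over $B_{10r}$ are at most $\log r$ and $\log^2r$, respectively.

The collision flux is

$$\sigma_V(d\beta)=\rho\,e^{\kappa gn_z-\kappa|v|^2/2}\,w_+\,dn\,dv .$$

By (1.1),

$$\gamma(dV)\sigma_V(d\beta)\ \text{ is invariant under }\ (V,n,v)\mapsto(-V',n,-v').\tag{1.2}$$

For a state $X$, let $X^{i,\beta}$ be $X$ with $V_i$ replaced by $V_i'$.

**Lemma 1.** *For small $\zeta$ the following hold.*

(a) *Almost every state has a unique tempered solution. The resulting flow $\Phi_t$ preserves $\mathbb P$, commutes with horizontal translations, and is reversed by the velocity flip $\Theta$.*

(b) *The solution is $r$-tame outside an event of probability $O(r^{-A})$, for every $A$. The probability that some molecule in $B_r$ exceeds speed $U$ during a unit time interval is at most $Cr^2e^{-U^2/4}$.*

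(c) *Let $r$ be large. Suppose two $r$-tame solutions have the same initial layer state over $B_r$ and the same atoms entering the layer there. Then they agree in the layer over $B_{r/2}$ for $0\le t\le\sqrt r$.*

(d) *Let $X_t^-$ be the state just before an atom-molecule collision, with the colliding atom erased. For $h\ge0$,*

$$\mathbb E\sum_{(t,i,\beta)}h(t,X_t^-,i,\beta)=\int dt\;\mathbb E\sum_i\int h(t,X,i,\beta)\,\sigma_{V_i}(d\beta).\tag{1.3}$$

### 1.3 The tagged molecule

Define an invariant measure on states with one tagged molecule by $\int h\,dm=\alpha^{-1}\mathbb E\sum_ih(X,i)$. Write $Q,V$ for the position and velocity of the tagged molecule. Then $m=dQ\otimes P$, where $P$ is the Palm measure. Equivalently, $P$ is obtained by conditioning on room for a molecule at $0$, inserting it, and erasing the atoms it covers. Formula (1.3) also holds for $m$, and the tameness bound also holds for $P$.

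Let $\omega_t$ be the state of the layer seen from the tagged molecule. Its future is determined by $\omega_0$ and the atoms with $z>1$, $v_z<0$. Its past is determined by $\omega_0$ and the atoms with $z>1$, $v_z>0$. These three objects are independent, so $\omega_t$ is a stationary Markov process under $P$. Its semigroup satisfies $S_t^*=\Theta S_t\Theta$.

Expectations $E$, norms and inner products refer to $P$ unless stated otherwise. Constants may depend on the model parameters and on fixed exponents.

## 2. Results.

**Theorem 1.** *There is an absolute constant $\zeta_0>0$ such that the following holds for $0<\zeta\le\zeta_0$ and all $\kappa,\rho,g>0$. The limit*

$$D=\lim_{\lambda\downarrow0}\frac12\int_0^\infty e^{-\lambda t}\,E[V(0)\cdot V(t)]\,dt$$

*exists, and $0<D<\infty$. Under $P$, the process $\varepsilon Q(t/\varepsilon^2)$ converges in law in $C([0,\infty),\mathbb R^2)$, as $\varepsilon\to0$, to Brownian motion with covariance $2Dt\,\mathrm{Id}$. Moreover, $E|Q(t)|^2/t\to4D$.*

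**Corollary 1.** *Let $c_0$ be continuous with compact support, and let $J\in C_c^\infty(\mathbb R^2)$. For each $t>0$, in $\mathbb P$-probability,*

$$\varepsilon^2\sum_ic_0(\varepsilon Q_i(0))\,J(\varepsilon Q_i(t/\varepsilon^2))\longrightarrow\alpha\int c(t,x)J(x)\,dx,$$

*where $\partial_tc=D\Delta c$ and $c(0,\cdot)=c_0$.*

*Remark.* Gravity may be arbitrarily weak. It serves only to bound the time an atom spends in the layer. The escape of atoms from the layer is essential to the proof, and we make no claim about a hard-sphere fluid filling space.

## 3. Outline of Proof of Theorem 1

Given the centers, the velocities and the atoms are independent. Let $\Pi_r$ average over the molecular velocities and the layer atoms within horizontal distance $r$ of the tagged molecule. Let $\Pi_r'$ average over the remaining ones. Thus $\Pi=\Pi_r\Pi_r'$ is the conditional expectation given the centers.

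For $\Psi=b\cdot Q+f(\omega)$, with $b\in\mathbb R^2$ and real $f\in L^2$, put

$$\mathcal E(\Psi)=\int_0^\infty e^{-t}\,E|\Psi(t)-\Psi(0)|^2\,dt .$$

Insert an intermediate time, average over it, and use stationarity. This gives

$$E|\Psi(t)-\Psi(0)|^2\le C_T\,\mathcal E(\Psi)\qquad(|t|\le T).\tag{3.1}$$

**Proposition 1.** *For $1\le q<2$ and $\epsilon>0$ there is $C$ such that, for all $r\ge1$, $b$ and $f$,*

$$\|f-\Pi_rf\|_q\le Cr^\epsilon\,\mathcal E(b\cdot Q+f)^{1/2}.$$

**Proposition 2.** *The process $\omega_t$ is ergodic.*

**Proposition 3.** *There is $c>0$ such that $\mathcal E(Q^1+f)\ge c$ for all $f\in L^2$, where $Q^1$ is the first coordinate of $Q$.*

*Proof of Theorem 1 assuming Propositions 1–3.* For small $\lambda>0$ set

$$u_\lambda=\int_0^\infty e^{-\lambda t}S_tV^1\,dt,\qquad \phi(\lambda)=\langle V^1,u_\lambda\rangle .$$

Then

$$M^\lambda_t=Q^1(t)+u_\lambda(\omega_t)-u_\lambda(\omega_0)-\lambda\int_0^tu_\lambda(\omega_s)\,ds\tag{3.2}$$

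is a martingale of variance $2t(\phi(\lambda)-\lambda\|u_\lambda\|_2^2)$. Hence $\mathcal E(u_\lambda)\le C(1+\phi(\lambda))$.

Since $\Pi_1V^1=0$, Proposition 1 and Hölder's inequality give

$$|\langle V^1,f\rangle|\le C\mathcal E(f)^{1/2}.\tag{3.3}$$

Taking $f=u_\lambda$ shows that $\phi(\lambda)$ and $\mathcal E(u_\lambda)$ are bounded.

*Step 1: the odd part of $u_\lambda$.* Let $G=\frac12(u_\lambda-\Theta u_\lambda)$, so that $\Pi G=0$.

Resample the variables averaged by $\Pi_r'$. Both the old and the new state have law $P$. By Lemma 1(b,c), the tagged velocities agree until time $\sqrt r$ outside an event of probability $O(r^{-A})$. For $r\ge\lambda^{-4}$ it follows that

$$\|G-\Pi_r'G\|_4\le C\lambda^{-1}\big(r^{-2}+e^{-\lambda\sqrt r}\big)\le C/r .$$

Put $r_k=2^k\lambda^{-4}$ and $G_k=\Pi'_{r_k}G$, and write $G=G_0+\sum_{k\ge0}(G_{k+1}-G_k)$. The first term is annihilated by $\Pi_{r_0}$, and the $k$-th difference by $\Pi_{r_{k+1}}$. For $2<p<4$, Proposition 1 gives

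$$|\langle G,f\rangle|\le C\big(\lambda^{-4\epsilon}\|G\|_p+1\big)\,\mathcal E(f)^{1/2}.$$

Interpolate between $\|G\|_2$ and $\|G\|_4\le C/\lambda$, with $p$ close to 2 and $\epsilon$ small. We obtain

$$|\langle G,f\rangle|\le C\lambda^{-1/4}(1+\|G\|_2)\,\mathcal E(f)^{1/2}.$$

Since $\langle G,u_\lambda\rangle=\|G\|_2^2$, the choice $f=u_\lambda$ yields $\|G\|_2\le C\lambda^{-1/4}$. Therefore

$$|\langle G,u_\mu\rangle|\le C\lambda^{-1/2}\qquad(0<\mu\le\lambda).\tag{3.4}$$

*Step 2: martingale approximation.* The resolvent identity, $S_t^*=\Theta S_t\Theta$ and $\Theta V^1=-V^1$ give

$$\phi(\lambda)-\phi(\mu)=(\lambda-\mu)\langle\Theta u_\lambda,u_\mu\rangle .$$

As $\Theta u_\lambda=u_\lambda-2G$, (3.4) implies

$$\frac{\phi(\lambda)-\phi(\mu)}{\lambda-\mu}=\langle u_\lambda,u_\mu\rangle+O(\lambda^{-1/2}).\tag{3.5}$$

In particular $\phi'(\lambda)=\|u_\lambda\|_2^2+O(\lambda^{-1/2})$. So $\phi+C\sqrt\lambda$ is increasing and bounded. Hence $D=\phi(0+)$ exists, and $\|u_\lambda\|_2^2$ is integrable at $0$. The resolvent identity also gives $\|u_\lambda\|_2\le2\|u_\mu\|_2$ for $\mu\le\lambda$. Thus $\lambda\|u_\lambda\|_2^2\to0$.

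For $\mu\le\lambda/2$, (3.5) gives

$$\tfrac12E(M_1^\lambda-M_1^\mu)^2=\langle u_\lambda-u_\mu,\mu u_\mu-\lambda u_\lambda\rangle\le(\lambda+\mu)\langle u_\lambda,u_\mu\rangle\le3|\phi(\lambda)-\phi(\mu)|+C\sqrt\lambda .$$

So $M^\lambda$ converges in $L^2$ to a martingale with stationary increments and variance $2Dt$. Take $\lambda=1/t$ in (3.2), and treat the second coordinate in the same way. We obtain a vector martingale $M$ with

$$\|Q(t)-M_t\|_2=o(\sqrt t).\tag{3.6}$$

Its covariance is $2Dt\,\mathrm{Id}$ by rotation invariance, and its increments are ergodic by Proposition 2. The martingale central limit theorem [16] gives convergence of the finite-dimensional distributions. The limit of $E|Q(t)|^2/t$ follows from (3.6).

*Step 3: tightness.* Sample $\omega$ at the times $\tau_k$ of an independent rate-one Poisson process, and call the resulting stationary chain $Z_k$. Then $\mathcal E(f)=E|f(Z_0)-f(Z_1)|^2$. By (3.3) and the Riesz theorem, there is a square integrable $h$ with

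$$V^1(Z_0)=E[h(Z_0,Z_1)\mid Z_0]-E[h(Z_{-1},Z_0)\mid Z_0].$$

Thus $\sum_{k\le n}V^1(Z_k)$ is the sum of a forward martingale, a backward martingale, and two stationary square integrable boundary terms. The process $\sum_{0<\tau_k\le t}V^1(Z_k)-Q^1(t)$ is also a martingale. All three martingales have stationary square integrable increments. They are therefore tight under diffusive scaling, with continuous limits, and so is $Q$.

*Step 4: positivity.* By (3.2) and Step 2, $\mathcal E(Q^1+u_\lambda)\to2D$. Proposition 3 gives $D>0$. ∎

## 4. Proof of Proposition 1

For real $k$ put $\psi=e^{ik\Psi}$, $\varphi=e^{ikf}$ and $\mathcal E_k=k^2\mathcal E(\Psi)$. By (3.1), $E|\psi(t)-\psi(0)|^2\le C\mathcal E_k$ for bounded $t$.

**Lemma 2.** *For every $\epsilon>0$ and all large $r$, uniformly in $k,b,f$,*

$$\|\varphi-\Pi_r\varphi\|_2^2\le Cr^\epsilon\mathcal E_k+Cr^{-2}.$$

*Proof of Proposition 1 assuming Lemma 2.* Let $\Delta$ be the change in $f$ when the variables averaged by $\Pi_r$ are resampled. For all large $R\ge r$, Lemma 2 gives

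$$E|e^{ik\Delta}-1|^2\le CR^\epsilon k^2\mathcal E(\Psi)+CR^{-1}.\tag{4.1}$$

If $|\Delta|\ge a$, the average of $|e^{ik\Delta}-1|^2$ over $k\in[0,2/a]$ is at least 1. Take $a=x\,\mathcal E(\Psi)^{1/2}$ and $R=r+x^2$. For large $x$ we get

$$P\big(|\Delta|>x\,\mathcal E(\Psi)^{1/2}\big)\le Cr^\epsilon x^{-2+2\epsilon}.$$

For $2\epsilon<2-q$, integration gives $\|\Delta\|_q\le Cr^\epsilon\mathcal E(\Psi)^{1/2}$. If $\mathcal E(\Psi)=0$, let $R\to\infty$ in (4.1) instead. Jensen's inequality completes the proof. ∎

### 4.1 Fast atoms

We now work in absolute coordinates, under $m$. Choose $s\le1/100$ so small that $\eta=20\kappa s^2$ satisfies $10^4\eta\le\min(\epsilon,1)/2$. Put

$$U=10\sqrt{\log r},\qquad T=2+2t_0 .$$

Let $I$ consist of the atom states with $z>1$, $v_z<0$, together with all states on backward free trajectories starting from

$$\{|x|\le5r,\ \ \sqrt{1-s^2}\le z\le1,\ \ |v_\parallel|\le U,\ \ v_z<-4sU\}.$$

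Let $O=\Theta I$. The *reduced state* $Y$ consists of the molecules and the atoms outside $I\cup O$. Write $E_I$ and $E_O$ for averaging over the atoms in $I$ and in $O$.

Call an evolution *calm* on a time interval if no molecule in $B_{6r}$ exceeds speed $U$ on it. Call a state calm if its evolution is calm on $[-T,T]$. Then:

$$\text{during a calm evolution, atoms of }O\text{ have no later collisions, and atoms of }I\text{ no earlier ones.}\tag{4.2}$$

To see this, consider the larger of $\sqrt{1-s^2}$ and the depth of the molecular surface. Over $B_{5r+1}$, this function is $2s$-Lipschitz in $x$ and $2sU$-Lipschitz in $t$. An atom of $O$ leaves the layer within that region, and its depth increases at a rate greater than $2sU+2sU$. The statement for $I$ follows by reversal.

Define

$$\hat m(dX,i,d\beta)=\mathbf 1_{\{|Q|\le2r,\ |Q_i|\le4r\}}\,m(dX)\,\sigma_{V_i}(d\beta).$$

By (1.2), the images of $\hat m$ under $X$ and under $X^{i,\beta}$ have density at most $C\sum_{|Q_i|\le4r}(1+|V_i|)$ with respect to $m$. A state fails to be calm with $\mathbb P$-probability $O(r^{-23})$, and $B_{4r}$ contains $O(r^2)$ molecules. By Cauchy–Schwarz,

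$$m(X\text{ not calm},\ |Q|\le3r)+\hat m(X\text{ or }X^{i,\beta}\text{ not calm})=O(r^{-2}).\tag{4.3}$$

For $0\le t\le1+t_0$ put

$$F_t=\psi\circ\Phi_{T-t},\qquad H=\psi\circ\Phi_{-T},\qquad f_t=E_IE_OF_t .$$

The function $f_t$ depends only on $Y$. By (4.2) and the bound $t_0$ on the residence time,

$$F_t=E_OF_t\quad\text{and}\quad H=E_IH\qquad\text{on calm states.}\tag{4.4}$$

Let $\mathrm{Var}_i$ denote variance in $V_i$ alone. Let $\mathcal R$ be the set of atom states over $B_{2r}$ that lie outside $I\cup O$ and outside the molecules. Define

$$\mathcal V=\int_0^{1+t_0}\!dt\int_{|Q|\le2r}\sum_{|Q_i|\le4r}\mathrm{Var}_i(f_t)\,dm,$$

$$\mathcal A_t=\int_{|Q|\le r}\int_{\mathcal R}|f_t(X+a)-f_t(X)|^2\,\nu(da)\,dm .$$

**Lemma 3 (Controlling the velocities).** $\mathcal V\le Cr^{\epsilon/2}(r^2\mathcal E_k+r^{-2})$.

**Lemma 4 (Flushing atoms out).** *For $0\le t\le1$, we have $\mathcal A_t\le C(\log r)^2\,\mathcal V+Cr^{-2}$.*

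*Proof of Lemma 2 assuming Lemmas 3 and 4.* Work in $L^2(m)$ on $\{|Q|\le r\}$. By (3.1), (4.3) and (4.4), consecutive terms of

$$\psi,\qquad H,\qquad E_IH,\qquad E_IF_t,\qquad f_t$$

have squared distance at most $C(r^2\mathcal E_k+r^{-2})$.

On this set, $\Pi_r$ averages only over variables located over $B_{2r}$. The Efron–Stein inequality and the Poisson Poincaré inequality therefore give

$$\int_0^1dt\int_{|Q|\le r}|f_t-\Pi_rf_t|^2\,dm\le\mathcal V+\sup_{t\le1}\mathcal A_t .$$

Hence

$$\pi r^2\|\varphi-\Pi_r\varphi\|_2^2=\int_{|Q|\le r}|\psi-\Pi_r\psi|^2dm\le Cr^\epsilon(r^2\mathcal E_k+r^{-2}).\qquad∎$$

### 4.2 Proof of Lemma 3

Call a collision *clean* if the incoming atom is in $I$ and the outgoing atom is in $O$. Put

$$\mathcal J=\int_0^{1+t_0}dt\int_{\rm clean}|f_t(X^{i,\beta})-f_t(X)|^2\,d\hat m .$$

*Step 1: we prove $\mathcal J\le C(r^2\mathcal E_k+r^{-2})$.* Let $h$ be the complex conjugate of $f_t(X^{i,\beta})-f_t(X)$ for clean collisions with $|Q|\le2r$ and $|Q_i|\le4r$. Let $h=0$ otherwise. Let $\chi$ indicate that the incoming atom, followed backward in free flight, meets no molecule. Define

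$$N=\sum_{(t,i,\beta):\,0<t\le1+t_0}h\chi\;-\;\int_0^{1+t_0}\sum_i\int h\chi\,\sigma_{V_i(t)}(d\beta)\,dt .$$

Consider the filtration generated by $H$, the past reduced states, and the past collision parameters. Erasing an atom counted in the first sum changes none of this information before its collision. Thus (1.3), applied to predictable functions, says that these collisions have stochastic intensity $\chi\sigma$. Consequently $N$ is the terminal value of a martingale, and

$$\int NH\,dm=0,\qquad \int|N|^2\,dm\le\mathcal J .$$

Next apply (1.3) to $NF_0$. If $X$ and $X^{i,\beta}$ are calm, (4.2) shows that $\chi=1$ and that the outgoing atom has no further effect. By (4.3),

$$\int NF_0\,dm=\int_0^{1+t_0}dt\int h\,[F_t(X^{i,\beta})-F_t(X)]\,d\hat m+O(r^{-2})=\mathcal J+O(r^{-2}).$$

The last equality holds because $h$ does not depend on the atoms in $I\cup O$.

The variable $N$ vanishes unless the tagged molecule visits $B_{2r}$ during $[0,T]$. The path length $\int_0^T|V|\,dt$ has Gaussian tails by Jensen's inequality. So the part of this event with $|Q(0)|>3r$ has $m$-measure $O(r^{-2})$. Cauchy–Schwarz and (3.1) now give

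$$\mathcal J\le\Big|\int N(F_0-H)\,dm\Big|+Cr^{-2}\le C\mathcal J^{1/2}(r^2\mathcal E_k+r^{-2})^{1/2}+Cr^{-2}.$$

*Step 2: the rate of clean kicks.* Let $|V|\le U$, and prescribe a kick $K=V-V'$ with $\eta U\le|K|\le3\eta U$. Choose any $|y|\in[s/2,s]$ and $|v_\parallel|\le1$, with $y$ in the direction of $K$. For large $r$, (1.1) gives

$$10sU\le w\le61sU,\qquad 8sU\le-v_z\le63sU,\qquad v_z'\ge8sU,\qquad|v'_\parallel|\le U .$$

So the collision is clean. In the variables $(|y|,v_\parallel,K)$,

$$w\,dn\,dv=\frac{(1+\kappa|y|^2)^2}{4\kappa^2|y|\,n_z^2}\;d|y|\,dv_\parallel\,dK .$$

Clean collisions therefore produce such kicks with a density at least

$$c\,e^{-\kappa(63sU)^2/2}\ge c\,e^{-100\eta U^2}\ge c\,r^{-\epsilon/2}.\tag{4.5}$$

*Step 3: joining two velocities by clean kicks.* Let $W,\tilde W$ be independent with law $\gamma$. Fix an integer $L\ge2\pi/\eta$ and put

$$W_l=W\cos\frac{\pi l}{2L}+\tilde W\sin\frac{\pi l}{2L},\qquad0\le l\le L .$$

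Let $K$ be independent and uniform on $\{1.5\eta U\le|K|\le2.5\eta U\}$. Join $W$ to $\tilde W$ by the steps $W_l\to W_l+K\to W_{l+1}$.

Outside an event of probability $O(r^{-25})$, all $|W_l|\le U$ and every step has length in $[\eta U,3\eta U]$. Each of the pairs $(W_l,W_l+K)$ and $(W_{l+1},W_l+K)$ has joint density at most a constant times the Gaussian density of its first entry. By (4.5), every function $\theta$ with $|\theta|\le1$ satisfies

$$\mathrm{Var}_\gamma\,\theta\le Cr^{\epsilon/2}\int\gamma(dV)\int_{\rm clean}|\theta(V')-\theta(V)|^2\,\sigma_V(d\beta)+Cr^{-25}.$$

Apply this to $f_t$ as a function of $V_i$, sum over $i$, and integrate. We get $\mathcal V\le Cr^{\epsilon/2}\mathcal J+Cr^{-2}$. Step 1 completes the proof. ∎

## 5. Flushing Atoms Out

*Proof of Lemma 4.* Let $d(X,a)$ be the conjugate of $f_t(X+a)-f_t(X)$ when $|Q|\le r$ and $a\in\mathcal R$, and zero otherwise. It depends on $X$ only through $Y$. By the Mecke equation,

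$$\mathcal A_t=\int\sum_{a\in X}d(X-a,a)\,[F_t(X)-F_t(X-a)]\,dm .\tag{5.1}$$

Start the evolution from $X$ at time $t$. Let $(t_l,i_l,\beta_l)$ be the collisions of $a$ with molecules; they all occur before $t+t_0$. Let $X_l$ be the state just before the $l$-th one, with $a$ erased.

Suppose we keep $a$ until some time and erase it then. The resulting value of $\psi$ at time $T$ changes only when the erasure time passes a collision of $a$. Since $a$ leaves the layer before $T$,

$$F_t(X)-F_t(X-a)=\sum_l\big[F_{t_l}(X_l^{i_l,\beta_l})-F_{t_l}(X_l)\big].\tag{5.2}$$

Call a collision *regular* if

$$|Q|\le2r,\qquad|Q_i|\le4r,\qquad n_z\ge r^{-10},\qquad|v_z|,|v_z'|\le\log r .$$

Keep the $l$-th term of (5.2) only if the first $l$ collisions are regular and the evolution is calm on $[t,t_l)$. The discarded terms form a tail, which telescopes and has modulus at most 2.

A term can be discarded only if the evolution is not calm, or is not $r$-tame, or has a collision near $B_{2r}$ with $n_z<r^{-10}$. The first two cases contribute $O(r^{-2})$ to (5.1), by Lemma 1(b) and Cauchy–Schwarz. The third contributes $O(r^{4-10})$, by (1.3).

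Applying (1.3) to the retained terms gives

$$\mathcal A_t=\int_t^{t+t_0}dt'\int_{\rm regular}\tilde d\;[F_{t'}(X^{i,\beta})-F_{t'}(X)]\,d\hat m+O(r^{-2}).$$

Here $\tilde d$ is found by evolving $X$ and the incoming atom backward to time $t$. It is the value of $d$ there, multiplied by the indicator that the term is retained.

That indicator includes calmness on $[t,t')$. By (4.2) and the backward invariance of $I$, it follows that $\tilde d$ does not depend on the atoms of $X$ in $I$. By (4.3) and (4.4), we may replace $F_{t'}$ by $E_OF_{t'}$ with error $O(r^{-2})$. Averaging over $I$ then replaces it by $f_{t'}$.

We now use Cauchy–Schwarz with the weight

$$\delta=v_z'-v_z=\frac{2wn_z}{1+\kappa|y|^2}.$$

Since $v_z$ only increases, the values of $\delta$ at the regular collisions of one atom sum to at most $2\log r$. Reading (1.3) backward, we get

$$\int dt'\int_{\rm regular}|\tilde d|^2\,\delta\;d\hat m\le2(\log r)\,\mathcal A_t .$$

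In $\delta^{-1}\sigma_V$ the factor $w$ cancels. So, uniformly in $V$,

$$\int_{n_z\ge r^{-10}}\delta^{-1}\,\sigma_V(d\beta)\le C\log r .$$

The weight $\delta$ is invariant under (1.2). Subtract the mean of $f_{t'}$ in $V_i$ from both of its values, and use (1.2) for the value at $X^{i,\beta}$. This gives

$$\int dt'\int_{\rm regular}\delta^{-1}\,|f_{t'}(X^{i,\beta})-f_{t'}(X)|^2\,d\hat m\le C(\log r)\,\mathcal V .$$

Thus $\mathcal A_t\le C(\log r)(\mathcal A_t\mathcal V)^{1/2}+Cr^{-2}$, which proves the lemma. ∎

## 6. Proof of Proposition 2

Let $f$ be bounded, with $f(\omega_t)=f(\omega_0)$ almost surely for each $t$. We must show that $f$ is constant. Proposition 1 gives $f=\Pi_rf$ for every $r$. Hence $f=\Pi f$ depends only on the centers.

*Moving one molecule.* Let $B$ be a small disk. Suppose that one center, tagged or not, lies in $B$, and that all others are at distance greater than 2 from $\bar B$. With positive conditional probability, no layer atom lies within horizontal distance 1 of $\bar B$.

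Evolve such a state without the chosen molecule. For small rational $\tau$, nothing enters the region that this molecule could occupy before time $\tau$. Reinsert it either at $q\in B$ with velocity $W$, or at $q'\in B$ with velocity $W+(q-q')/\tau$, where $q+\tau W\in B$. The two evolutions have the same centers at time $\tau$. Both initial laws are absolutely continuous with respect to $m$. So $f$ takes the same value at $q$ and $q'$, for almost every choice.

Thus $f$ is almost everywhere locally constant in each center. By Fubini's theorem, outside a null set it is unchanged by any admissible continuous motion of finitely many molecules.

*Leaving the cage.* Cluster sizes have exponential tails (Section 9). Hence every bounded set is met or surrounded by only finitely many clusters. The complement of the closed disks of radius 4 about the untagged centers therefore has a unique unbounded component $\mathcal W$.

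With those centers fixed, $f$ is constant as the tagged center moves in $\mathcal W$. This constant is a translation invariant function of the Gibbs process, so it is deterministic. It remains to move the tagged center into $\mathcal W$.

Take the outermost cluster that contains or surrounds the tagged molecule. Let $\mathcal S$ be the finite set of molecules belonging to it or surrounded by it. Slide the rightmost member of $\mathcal S$ to the right by slightly more than 4. It recedes from the other members and stays at distance greater than 4 from all remaining centers. It is then in the unbounded component defined by the other molecules.

If it is the tagged molecule, we are done. Otherwise, carry it through that component to a distant point at distance greater than 8 from all centers. This decreases $|\mathcal S|$, so the procedure terminates. ∎

## 7. Proof of Proposition 3

Let $\Psi=Q^1+f$. Sample an untagged state from $\mathbb P$. Call $q\in\mathbb Z^2$ *open* if no center lies within distance 10 of it. At a point $q$ with enough room, insert a tagged molecule with an independent Gaussian velocity and erase the atoms it covers. Let $\Psi^q=q^1+f^q$ be the resulting value of $\Psi$.

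**Lemma 5.** *For a lattice unit vector $e$,*

$$\mathbb E\big[\mathbf 1_{\{0\text{ open}\}}\,|\Psi^0-\Psi^e|\big]\le C\,\mathcal E(\Psi)^{1/2}.$$

*Proof of Proposition 3 assuming Lemma 5.* Declare an edge open if both endpoints are open. Use domination by a Poisson process, followed by the theorem that a finite-range dependent field of density close to 1 dominates a Bernoulli field of density close to 1 [19]. For small $\zeta$, the open edges then dominate supercritical bond percolation.

By [13, Lemma 11.22], with probability tending to 1 the square $[0,n]^2$ has at least $cn$ edge-disjoint open left-right crossings. Along each crossing, the absolute increments of $\Psi^q$ sum to at least $n$ minus the values of $|f^q|$ at the two ends. Each boundary vertex is used at most four times. Summing and taking expectations gives

$$cn^2\le Cn^2\,\mathcal E(\Psi)^{1/2}+Cn\|f\|_1 .$$

Let $n\to\infty$. ∎

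*Proof of Lemma 5.* Work on the event that $0$ is open. For $\psi=e^{ik\Psi}$ and large $r$, put $\Gamma^2=r^\epsilon\mathcal E_k+r^{-2}$.

Suppose two random states have laws at most $CP$ when seen from the tagged molecule. Suppose also that they differ only in variables averaged by $\Pi_r$. By Lemma 2, their values of $\psi$ differ by at most $C\Gamma$ in $L^2$. Call this a *local change*.

Put $\tau=1/\lceil\log r\rceil$. By a local change, erase the layer atoms over $B_8$. Erase also the atoms that would enter the layer there before time $\tau$; this does not affect $\psi$ at time 0. Let $W$ be uniform in the unit disk.

Compare the state with the tagged molecule at $l\tau e$ with velocity $W+e$, and the state with it at $(l+1)\tau e$ with velocity $W$. Here $0\le l<1/\tau$. Both laws are at most $CP$.

If the first evolution is $r$-tame, nothing travels farther than 1 by time $\tau$. The tagged molecule then has no collision in either evolution. At time $\tau$ the two states differ only in the tagged velocity, which is a local change. By (3.1) and Lemma 1(b), the initial values of $\psi$ differ by at most $C\Gamma$ in $L^2$.

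Between consecutive steps, we reset the tagged velocity by another local change. Summing the $1/\tau$ steps gives

$$\mathbb E\,\mathbf 1_{\{0\text{ open}\}}\big|e^{ik(\Psi^0-\Psi^e)}-1\big|^2\le Cr^{2\epsilon}k^2\mathcal E(\Psi)+Cr^{-1}.$$

This is an estimate of the form (4.1). The argument following (4.1) proves the lemma. ∎

## 8. Proof of Corollary 1

Let $M_i$ be the martingale in (3.6) for molecule $i$, and put $\xi_{i,k}=M_i(k+1)-M_i(k)$. These are martingale differences for the filtration $\mathcal F_k$ of the layer. Set

$$n=\lfloor t/\varepsilon^2\rfloor,\qquad y_{i,k}=\varepsilon(Q_i(0)+M_i(k)),\qquad J_k=e^{(t-k\varepsilon^2)D\Delta}J .$$

Taylor's formula and (3.6) give

$$J(\varepsilon Q_i(t/\varepsilon^2))=J_0(\varepsilon Q_i(0))+\varepsilon\sum_{k<n}\nabla J_k(y_{i,k})\cdot\xi_{i,k}+o(1),$$

where the error is in Palm $L^1$, uniformly in the starting point. For the second-order terms we used that the averages of $\xi_{i,k}\otimes\xi_{i,k}$ over long blocks tend to $2D\,\mathrm{Id}$ in $L^1$. This follows from the ergodic theorem for the quadratic variation.

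Multiply by $\varepsilon^2c_0(\varepsilon Q_i(0))$ and sum over $i$. By spatial ergodicity, the first term converges to $\alpha\int c_0J_0$, which is the claimed limit.

For the martingale term, replace $\xi_{i,k}$ by its conditional expectation $\xi^R_{i,k}$ given $\mathcal F_k$ and the atoms entering within distance $R$ of $Q_i(k)$ during $(k,k+1]$. The total $L^1$ error is at most $C\|\xi-\xi^R\|_2$. It tends to zero as $R\to\infty$, uniformly in $\varepsilon$.

Given $\mathcal F_k$, the new increments are centered, and they are independent for molecules farther apart than $2R$. The hard core bounds the number of closer molecules by $CR^2$. The remaining sum therefore has variance at most $C\varepsilon^6\cdot n\cdot\varepsilon^{-2}R^2$, which tends to zero with $\varepsilon$. ∎

## 9. Proof of Lemma 1

*Part (c).* Divide time into steps of length $1/\log r$. In one step, each body in the layer over $B_r$ travels at most 1. Different clusters can then neither collide nor hit the same atom. So each cluster evolves autonomously, together with the atoms within distance 3 of it.

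The radius of agreement therefore decreases by at most $\log^2r+C$ per step. The total loss up to time $\sqrt r$ is less than $r/2$. The same argument proves uniqueness of tempered solutions.

*Parts (a) and (b).* First replace the plane by a large torus, and close the vessel by a reflecting bottom. This is a finite Hamiltonian system with elastic reflections. Its flow is defined almost everywhere, is reversible, and preserves the Gibbs measure, with the usual flux measure on collisions [7]. Sending the bottom to infinity gives the stationary torus process.

A high speed in a region must be present initially, enter through its boundary, or be created in a collision. Gravity adds only a bounded amount within the layer. The Gaussian flux measures thus give the speed estimates in (b), uniformly in the torus.

The expected number of chains of $l$ centers that start in $B_{11r}$ and have successive distances at most 10 is at most $Cr^2(100\pi\zeta)^l$. Apply this at the multiples of $1/\log r$ and use the speed bound. For small $\zeta$, this gives the cluster estimate at all times $|t|\le\sqrt r$.

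The torus data converge locally in total variation to $\mathbb P$. Fix $r_0<r_1$. With probability $1-O(r_0^{-A})$, the data over $B_{r_1}$ agree with those of a torus solution that is $r$-tame for every integer $r\in[r_0,r_1]$. By (c) and its time reversal, all such solutions agree on $B_{r/2}\times[-\sqrt r,\sqrt r]$.

Let $r_1\to\infty$ and then $r_0\to\infty$. We obtain a tempered solution almost surely, which is the local limit of the torus processes. Invariance, reversibility and (b) pass to the limit.

The same estimates hold on a slightly larger disk. Since $m$ restricted to $\{|Q|\le1\}$ is dominated by a multiple of $\mathbb P$, the tameness bound also holds under $P$.

*Part (d).* Adding an atom does not affect the motion before its first collision. Parametrizing its initial state by the time and data of that collision turns $\nu$ into $dt\,\sigma_{V_i}(d\beta)$.

The Mecke equation therefore proves (1.3) on an interval $(0,\tau]$, provided both sides retain only atoms that have flown freely since time 0. By stationarity, we may apply this on consecutive intervals of length $\tau=2^{-l}$. Monotone convergence as $l\to\infty$ removes the restriction. ∎
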